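\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem*{claim}{Claim}

\newcommand\Nbb{\mathbb{N}}
\newcommand\Zbb{\mathbb{Z}}
\newcommand\Rbb{\mathbb{R}}
\newcommand\Tbb{\mathbb{T}}
\newcommand\Ebb{\mathbb{E}}
\newcommand\Aut{\operatorname{Aut}}

\title[Mackey's theorems and nuclearity]{Mackey's theorems on measurable actions\\ and nuclearity of abelian Polish groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For locally compact groups, Boolean actions have spatial models, these models are unique, and almost cocycles can be made strict. We will determine how far these theorems of Mackey extend among locally quasi-convex abelian Polish groups. If such a group is nuclear in the sense of Banaszczyk, then all three theorems hold for it. If it is not, then the cocycle theorem fails for it, and a locally isomorphic group violates the other two theorems and has a whirly action. In particular, the cocycle theorem holds for many Polish groups which are not locally compact, which answers a question of Becker. The positive results rest on a substitute for Haar measure, which we also construct on the groups $C^\infty(M,S)$.
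\end{abstract}

\maketitle

\section{Introduction}

Let $G$ be a Polish group and let $(X,\mu)$ be a standard probability space. A \emph{Boolean action} of $G$ is a continuous homomorphism into the Polish group $\Aut^*(\mu)$ of nonsingular automorphisms of $(X,\mu)$. A Borel action of $G$ on $X$ under which $\mu$ is quasi-invariant induces a Boolean action, and is called a \emph{spatial model} of it. Given such a Borel action and a Polish group $H$, an \emph{almost cocycle} is a Borel map $\alpha:G\times X\to H$ such that, for all $g,h\in G$,
\[
\alpha(gh,x)=\alpha(g,hx)\,\alpha(h,x)\qquad\text{for a.e. }x.
\]
It is \emph{strict} if this identity holds for every $x$.

Mackey's theory of actions of a locally compact Polish group $G$ depends on three statements (see \cite{Mackey} and \cite[Appendix B]{Zimmer}).
\begin{itemize}
\item[(P)] \emph{Point realization.} Every Boolean action of $G$ has a spatial model.
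\item[(U)] \emph{Uniqueness.} Let $X,Y$ be standard Borel $G$-spaces and let $\mu$ be quasi-invariant on $X$. If $\phi:X\to Y$ is Borel and, for each $g$, $\phi(gx)=g\phi(x)$ a.e., then $\phi$ agrees a.e.\ with a Borel map which is equivariant on a $G$-invariant conull Borel set.
\item[(C)] \emph{The cocycle theorem.} For every almost cocycle $\alpha$ there is a strict Borel cocycle $\alpha'$ such that, for each $g$, $\alpha'(g,x)=\alpha(g,x)$ a.e.
\end{itemize}
By (U), any two spatial models of a Boolean action are isomorphic on invariant conull sets. The classical proofs of all three statements integrate against Haar measure.

Most work beyond the locally compact case has concerned (P) for measure preserving actions. Glasner, Tsirelson, and Weiss \cite{GTW} called such an action \emph{whirly} if, for all sets $A,B$ of positive measure, there are elements $g$ arbitrarily close to the identity with $\mu(gA\cap B)>0$. They proved that a whirly action on an atomless space has no spatial model. Measure preserving Boolean actions do have spatial models if $G$ is a closed subgroup of $S_\infty$ \cite{GW} or, more generally, the isometry group of a locally compact separable metric space \cite{KS}. Moore and Solecki \cite{MS} then found a whirly action of the abelian group $C(M,\Tbb)$, for $M$ an uncountable compact metric space, and conjectured that groups of smooth maps behave differently. Infinite and quasi-invariant measures are considered in \cite{HL} and \cite{AP}.

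Less is known about the other two statements. An example of Kolmogorov shows that (U) fails for $S_\infty$. Becker \cite{Becker} showed that (C) fails for some Polish groups and left open whether it holds for any Polish group which is not locally compact. To our knowledge this question has remained open.

In the present article we will locate the boundary for all three statements in the abelian case. We work with \emph{locally quasi-convex} groups, the standard class for duality theory. It contains the locally compact abelian groups, the Fr\'echet spaces, the groups $C(M,\Tbb)$, and all of their subgroups. The boundary turns out to be Banaszczyk's class of \emph{nuclear groups} \cite{Ban}. That class contains the locally compact abelian groups and the nuclear spaces, and it is closed under subgroups, Hausdorff quotients, and products. Every nuclear group is locally quasi-convex.

\begin{thm}\label{T:main}
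The following are equivalent for a locally quasi-convex abelian Polish group $G$.
\begin{enumerate}
\item $G$ is nuclear.
\item $G$ satisfies {\rm(C)}.
\item Every Polish group locally isomorphic to $G$ satisfies {\rm(P)}.
\item Every Polish group locally isomorphic to $G$ satisfies {\rm(U)}.
\item No Polish group locally isomorphic to $G$ has a whirly action on an atomless probability space.
\end{enumerate}
\end{thm}

Thus (C) holds for $\Zbb^\Nbb$, $\Rbb^\Nbb$, the Schwartz space, and their closed subgroups and quotients, which answers Becker's question. It fails for $C(M,\Tbb)$ whenever $M$ is infinite, since that group is locally isomorphic to an infinite dimensional Banach space. The reference to local isomorphism cannot be removed from (5), because $C(M,\Tbb)$ has no whirly action when $M$ is countable (see the introduction of \cite{MS}). For Fr\'echet spaces it can be removed throughout, as we explain in the final section. The theorem is a counterpart for group actions of Minlos's theorem and its converse.

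The positive half of Theorem~\ref{T:main} does not use commutativity. We will isolate a substitute for Haar measure, called a \emph{local Haar sequence}, and prove that it yields (P), (U), and (C) for an arbitrary Polish group (Theorem~\ref{T:haar}). This also gives nonabelian examples.

\begin{thm}\label{T:current}
If $M$ is a closed manifold and $S$ is a compact Lie group, then $C^\infty(M,S)$ satisfies {\rm(U)} and {\rm(C)}.
\end{thm}
\noindent
The proof passes through a smoothing lemma which also gives (P), the statement conjectured in \cite{MS}, for these groups.

Several ideas are borrowed. The passage from $G$-continuous functions to spatial models is from \cite{GTW}. F{\o}lner conditions modulo small perturbations were introduced by Schneider and Thom \cite{ST}. The estimate for Gaussian measures on lattices is Banaszczyk's \cite{Ban93}. Becker \cite{Becker} related (C) to continuity properties of cocycles. Lemma~\ref{L:current} combines a Nash--Moser scheme with the adapted shifts familiar from quasi-invariance theorems on path and loop groups \cite{MM}.

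We write $\Tbb=\Rbb/\Zbb$ and use additive notation for abelian groups. A \emph{neighborhood} is always a neighborhood of the identity. The total variation distance between probability measures is $\sup_A|\nu(A)-\nu'(A)|$. We refer to \cite{Kechris} and \cite{BK} for descriptive set theory and Polish group actions.

\section{The construction}

\begin{defn}\label{D:haar}
Let $U$ be a neighborhood in a Polish group $G$. A \emph{local Haar sequence} in $U$ is a sequence $(\nu_n)$ of finitely supported probability measures on $U$ with the following property. For every $\epsilon>0$ there is a neighborhood $V$ such that, for each $g\in V$, each neighborhood $W$, and all sufficiently large $n$, there are random elements $h,h'$, both with law $\nu_n$, satisfying
\[
\Pr(hg\in Wh')\ge 1-\epsilon .
\]
We say that $G$ \emph{has local Haar sequences} if there is one in every neighborhood.
\end{defn}

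Having local Haar sequences depends only on the local isomorphism type of $G$. It suffices to produce compactly supported measures $\nu_n$. Indeed, if $(W_n)$ is a decreasing neighborhood basis, we can replace $h$ by a point of $W_nh$ chosen from a finite subset of the support of $\nu_n$. In particular, locally compact groups have local Haar sequences: take each $\nu_n$ to be one fixed measure with a continuous, compactly supported density for right Haar measure.

We recall the definition of nuclearity. If $p,q$ are seminorms on a real vector space, both given by positive semidefinite quadratic forms, let $d_k(p,q)$ be the infimum of those $t$ such that $q\le tp$ on a subspace of codimension less than $k$. An abelian group $G$ is \emph{nuclear} if for every neighborhood $U$, every $c>0$, and every $m$, there are a vector space $E$, such seminorms $p,q$ on $E$, a subgroup $K\le E$, and a homomorphism $\phi:K\to G$ such that
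\begin{itemize}
\item $d_k(p,q)\le ck^{-m}$ for all $k\ge1$;
\item $\phi(K\cap\{p\le1\})$ is a neighborhood;
\item $\phi(K\cap\{q\le 1\})\subseteq U$.
\end{itemize}
The definition in \cite[\S7]{Ban} allows arbitrary symmetric convex sets in place of the two balls, and gives the same class of groups.

\begin{lem}\label{L:nuclear}
Every nuclear Polish group has local Haar sequences.
\end{lem}

\begin{proof}
We first prove the following statement. For every neighborhood $U$ and $0<\epsilon<1/6$ there is an open neighborhood $V$ such that, for all $g_1,\dots,g_r\in V$, some finitely supported probability measure on $U$ is within total variation $6\epsilon$ of each of its translates by the $g_i$.

Apply the definition with $m=1$ and $c=\epsilon^{3/2}$, so that $\sum_k d_k(p,q)^2\le2\epsilon^3$. Let $V$ be the interior of $\phi(K\cap\{p\le1\})$. Write $g_i=\phi(x_i)$ with $p(x_i)\le1$, and define quadratic forms on $\Rbb^r$ by
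\[
P(z)=p\Big(\sum z_ix_i\Big)^2+|z|^2,\qquad Q(z)=q\Big(\sum z_ix_i\Big)^2 .
\]
Let $P(\cdot,\cdot)$ be the inner product associated with $P$. By the minimax principle, $Q(z)=\sum_k\lambda_kP(z,u_k)^2$ for a $P$-orthonormal basis $(u_k)$ and numbers $\lambda_k\le d_k(p,q)^2$.

Let $z\in\Zbb^r$ be random, with law $\rho$ proportional to $e^{-\epsilon^2P(z)}$. By Poisson summation, $\sum_{z}e^{-\epsilon^2P(z-u)}$ is largest at $u=0$. Hence
\[
\Ebb\, e^{2\epsilon^2P(z,u)}\le e^{\epsilon^2P(u)}\qquad(u\in\Rbb^r).
\]
Comparing second order terms at $u=0$ gives $\Ebb\,P(z,u)^2\le P(u)/2\epsilon^2$. Therefore $\Ebb\,Q(z)\le\epsilon$.

If $e$ is a standard basis vector, then $P(e)\le2$. By symmetry of $\rho$ and Jensen's inequality,
\[
\sum_z\sqrt{\rho(z)\rho(z-e)}=\Ebb\,e^{\epsilon^2P(z,e)-\epsilon^2P(e)/2}\ge e^{-\epsilon^2}.
\]
So $\rho$ and its translate by $e$ are within total variation $(1-e^{-2\epsilon^2})^{1/2}\le2\epsilon$. Condition $\rho$ on a finite subset of $\{Q\le1\}$ of measure at least $1-2\epsilon$, and push it forward by $z\mapsto\sum z_ig_i$. The resulting measure is as required.

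Now fix $U$, and choose neighborhoods $U_k$ with $U_1+\dots+U_n\subseteq U$ for all $n$. Let $V_k$ be given by the statement for $U_k$ and $6\epsilon=2^{-k}$. Let $(g_i)$ be dense in $G$, let $\nu_{k,n}$ be a measure on $U_k$ which works for $V_k\cap\{g_1,\dots,g_n\}$, and put $\nu_n=\nu_{1,n}*\dots*\nu_{n,n}$. Given $g\in V_k$ and $W$, pick $g_i\in V_k$ with $g-g_i\in W$. For $n\ge i,k$ there are $h,h'$ with law $\nu_n$ such that $h+g_i=h'$ with probability at least $1-2^{-k}$. On this event $h+g\in W+h'$.
\end{proof}

\begin{lem}\label{L:current}
If $M$ is a closed manifold and $S$ is a compact Lie group, then $C^\infty(M,S)$ has local Haar sequences.
\end{lem}

\begin{proof}
Regard $S$ as a matrix group with Lie algebra $\mathfrak s$, and let $d=\dim M$. Fix a Riemannian metric, let $\Lambda=(1+\Delta)^{1/2}$, and put $\|x\|_k=\|\Lambda^kx\|_{L^2}$. Fix an integer $r>d/2$. Let $\theta_j=2^{j^2}$ and let $\Pi_j$ be the spectral projection of $\Lambda$ for $[1,\theta_j]$ in $C^\infty(M,\mathfrak s)$, with range $E_j$. Then $\dim E_j=O(\theta_j^d)$, and for $k\ge r$
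\[
\|x\|_k\le\theta_j^{k-r}\|x\|_r\quad(x\in E_j),\qquad
\|y-\Pi_jy\|_r\le\theta_j^{r-k}\|y\|_k .
\]

For small $x,y,z\in\mathfrak s$ put $R(x,y,z)=\log(e^xe^ye^{-x-z})$. Since $R(x,y,y)$ vanishes when $x=0$ or $y=0$, we can write
\[
R(x,y,z)=A(x,y,z)[y-z]+B(x,y)[x,y],
\]
where $A$ and $B$ are smooth, with values in the linear and the bilinear maps respectively. Apply $R$ pointwise to $x,y\in C^\infty(M,\mathfrak s)$ and $z=\Pi_jy$. Moser's estimates for products and compositions \cite[\S13.3]{Taylor} give $c>0$ such that, if $\|x\|_r,\|y\|_r\le c$ and $k\ge r$, then
\begin{equation}\label{E:moser}
\begin{split}
\|R(x,y,z)\|_k&\le C_k\big(\|y\|_k+\|x\|_k\|y\|_r\big),\\
\|R(x,y,z)\|_r&\le C_r\big(\|y-z\|_r+\|x\|_r\|y\|_r\big).
\end{split}
\end{equation}

A given neighborhood $U$ contains a ball about $1$ for some norm $\|\cdot\|_l$ with $l\ge r$. Put $\rho_j=\delta\theta_j^{-l}$. For $j\ge1$ let the $x_j$ be independent, with $x_j$ uniformly distributed in the $\|\cdot\|_r$-ball $B_j\subseteq E_j$ of radius $\rho_j$. Let $\nu_n$ be the law of $h=e^{x_n}\cdots e^{x_1}$. Since $\sum_j\|x_j\|_l=O(\delta)$ and $H^l$ is a Banach algebra, $\nu_n$ is supported in $U$ for all $n$ once $\delta\le c$ is small enough.

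Given $g=e^y$, define
\[
y_1=y,\qquad x_j'=x_j+\Pi_jy_j,\qquad y_{j+1}=R(x_j,y_j,\Pi_jy_j).
\]
Then $e^{x_j}e^{y_j}=e^{y_{j+1}}e^{x'_j}$, and so
\[
hg=e^{y_{n+1}}h',\qquad\text{where }h'=e^{x_n'}\cdots e^{x_1'}.
\]
Fix $k\geq r$ and let $b_j=\|y_j\|_k+\theta_j^{k-r}\rho_j\|y_j\|_r$. As long as $\|y_j\|_r\le c$, \eqref{E:moser} gives $\|y_{j+1}\|_k\le Cb_j$ and $\|y_{j+1}\|_r\le C\theta_j^{r-k}b_j$. The numbers $(\theta_{j+1}/\theta_j)^{k-r}\rho_{j+1}$ are bounded in $j$, so $b_{j+1}\le C'b_j$. After enlarging $C_k$, we obtain
\begin{equation}\label{E:decay}
\|y_j\|_k\le C_k^j\|y\|_k,\qquad \|y_j\|_r\le C_k^j\theta_{j-1}^{r-k}\|y\|_k .
\end{equation}

Put $k_0=r+4(d+l)+1$. If $\|y\|_{k_0}$ is small, then \eqref{E:decay} with $k=k_0$ shows by induction that $\|y_j\|_r\le c$ for all $j$. Hence \eqref{E:decay} holds for all $j$ and $k$. The inequality $\|y_j\|_k^2\le\|y_j\|_r\|y_j\|_{2k-r}$ now shows that $y_j\to0$ in $C^\infty$, uniformly in the $x_i$.

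Finally, $y_j$ depends only on $x_1,\dots,x_{j-1}$. So the map $(x_j)_{j\le n}\mapsto(x_j')_{j\le n}$ is injective and preserves Lebesgue measure. The total variation distance between the laws of $h$ and $h'$ is therefore at most
\[
\sum_j\Pr(x_j'\notin B_j)\le\sum_j\frac{\dim E_j\,\sup\|y_j\|_r}{\rho_j}\le C''\|y\|_{k_0}.
\]
In the last step we used \eqref{E:decay} and the inequality $\theta_j\le\theta_{j-1}^4$ for $j\ge2$. The constant $C''$ does not depend on $n$, so Definition~\ref{D:haar} is satisfied.
\end{proof}

\section{Mackey's theorems without Haar measure}

\begin{thm}\label{T:haar}
A Polish group which has local Haar sequences satisfies {\rm(P)}, {\rm(U)}, and {\rm(C)}.
\end{thm}

Throughout this section $G$ is such a group and $\Gamma$ is a countable dense subgroup of $G$. We will use the following observation twice. A local Haar sequence remains one if each $\nu_n$ is replaced by a finite convex combination of terms $\nu_m$ with $m\ge n$. Suppose that we are given countably many bounded sequences in $L^\infty(\mu)$ whose $n$th terms depend affinely on $\nu_n$. By weak compactness in $L^2$ and Mazur's lemma, we may then assume that they all converge a.e.

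Fix a Boolean action of $G$ on $(X,\mu)$. Its Radon--Nikodym cocycle $c$ is defined by
\[
\int u(gx)e^{c(g,x)}\,d\mu(x)=\int u\,d\mu .
\]
Let $H$ be a Polish group with a left invariant metric $d$. We assume either that $H$ is trivial, or that the action is spatial and an almost cocycle $\alpha$ into $H$ is given. As $g\to1$, both $c(g,\cdot)$ and $d(\alpha(g,\cdot),1)$ tend to $0$ in measure. For $\alpha$, this holds because $\alpha$ and the action together define a Borel, hence continuous, homomorphism into the Polish group $L^0(\mu,H)\rtimes\Aut^*(\mu)$.

For $\xi=(x,a,t)\in X\times H\times\Rbb$ put
\[
g\xi=\big(gx,\ \alpha(g,x)a,\ t+c(g,x)\big).
\]
For given $g$ and $h$, the identity $g(h\xi)=(gh)\xi$ holds for a.e.\ $x$ and all $a,t$. We give $H\times\Rbb$ the sum metric, for which $g$ acts isometrically on each fiber.

\begin{lem}\label{L:smooth}
Let $u:X\to[0,1]$ be Borel, let $\eta>0$, and put
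\[
f_0(x,a,t)=u(x)\,\big(1-d(a,1)-|t|\big)_+ .
\]
There is a Borel function $f:X\times H\times\Rbb\to[0,1]$, $1$-Lipschitz in $(a,t)$, such that:
\begin{enumerate}
\item[(a)] $\omega(g)=\operatorname{ess\,sup}_x\sup_{a,t}|f(g\xi)-f(\xi)|$ tends to $0$ as $g\to1$;
\item[(b)] $\int\sup_{a,t}|f-f_0|\,d\mu\le\eta$;
\item[(c)] if $H$ is trivial, then $\iint f(x,t)e^{-t}\,dt\,d\mu(x)<\infty$.
\end{enumerate}
\end{lem}

\begin{proof}
Define
\[
r(g,x)=\min\big(1,\ |u(gx)-u(x)|+d(\alpha(g,x),1)+|c(g,x)|\big)
\]
and $\bar r(g)=\int r(g,x)\,d\mu$. Then $\bar r(g)\to0$ as $g\to1$. By left invariance of $d$, we have $|f_0(g\xi)-f_0(\xi)|\le r(g,x)$.

Take a local Haar sequence in a neighborhood on which $\bar r\le\eta$, and for $n\ge1$ put $f_n(\xi)=\sum_h\nu_n(h)f_0(h\xi)$. We may assume that $f_n(\cdot,a,t)$ converges a.e.\ for each $(a,t)$ in a countable dense set. The $f_n$ are $1$-Lipschitz in $(a,t)$, so for a.e.\ $x$ they converge for all $(a,t)$. Call the limit $f$. Fatou's lemma gives (b). It also gives (c), because the measure $e^{-t}\,dt\,d\mu$ is invariant.

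To prove (a), we first show that for all $w,k\in G$ and each fixed $(a,t)$,
\begin{equation}\label{E:error}
\int|f_0(wk\xi)-f_0(k\xi)|\,d\mu(x)\le e^{1+|t|}\big(\bar r(w)+\bar r(w^{-1})\big).
\end{equation}
Where $f_0(k\xi)\ne0$ we have $|t+c(k,x)|<1$. There the integrand is at most $e^{1+|t|}\,r(w,kx)\,e^{c(k,x)}$, a function whose integral is $e^{1+|t|}\bar r(w)$. The set where $f_0(wk\xi)\ne0$ is handled in the same way, with $wk$ and $w^{-1}$ in place of $k$ and $w$. This proves \eqref{E:error}.

Given $\epsilon$, let $V$ be as in Definition~\ref{D:haar}. Let $g\in V$ and let $W$ be a symmetric neighborhood. For large $n$, the coupling $(h,h')$ and \eqref{E:error} give
\[
\int\big(|f_n(g\xi)-f_n(\xi)|-\epsilon\big)_+\,d\mu(x)\le2e^{1+|t|}\sup_{w\in W}\bar r(w).
\]
Let $n\to\infty$ and then shrink $W$. For each $(a,t)$ we get $|f(g\xi)-f(\xi)|\le\epsilon$ for a.e.\ $x$. By the Lipschitz property, $\omega(g)\le\epsilon$.
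\end{proof}

\begin{proof}[Proof of {\rm(P)}]
Take $H$ trivial. The function $F(x)=\sup_tf(x,t)$ satisfies $\|F-u\|_1\le\eta$ and $\|F\circ g-F\|_\infty\le\omega(g)$. So the functions with norm continuous orbit in $L^\infty(\mu)$ are dense in $L^1(\mu)$. Choose countably many of them which are still dense. They generate a separable, invariant, unital $C^*$-subalgebra of $L^\infty(\mu)$ on which $G$ acts continuously in norm. Its spectrum is a compact metrizable $G$-space, and with the measure induced by $\mu$ it is a spatial model.
\end{proof}

Say that a finite measure $\lambda\ll\mu$ is \emph{$U$-bounded} if there is a finite measure $\lambda'\ll\mu$ with $h_*\lambda\le\lambda'$ for all $h\in U$. Let $X_U$ be the essential union of the sets $\{d\lambda/d\mu>0\}$ over all $U$-bounded $\lambda$. Observe that, modulo null sets,
\begin{equation}\label{E:conj}
\gamma X_{U'}\subseteq X_U\qquad\text{whenever }\gamma^{-1}U\gamma\subseteq U'.
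\end{equation}

\begin{lem}\label{L:bounded}
$\mu(X_U)\to1$ as $U$ shrinks to the identity.
\end{lem}

\begin{proof}
Apply Lemma~\ref{L:smooth} with $H$ trivial and $u=1$. The set $K=\{x:f(x,0)>3/4\}$ has measure at least $1-4\eta$. Let $U$ be a neighborhood on which $\omega\le1/4$, and put $\Phi(x)=16\int f(x,t)e^{-t}\,dt$. By (c), $\Phi$ is integrable.

If $h\in U$, then $f(hx,c(h,x))>1/2$ for a.e.\ $x\in K$. Since $f$ is $1$-Lipschitz in $t$, it follows that $1\le\Phi(hx)e^{c(h,x)}$ a.e.\ on $K$. Thus $h_*(\mu|_K)\le\Phi\mu$, and $\mu|_K$ is $U$-bounded.
\end{proof}

\begin{proof}[Proof of {\rm(U)}]
Every Borel $G$-space is isomorphic to an invariant Borel subset of a compact metrizable space on which $G$ acts continuously \cite[\S2.6]{BK}. So we may assume that $X$ and $Y$ are such compact spaces.

\begin{claim}
Let $f:Y\to[0,1]$ be continuous, let $\eta>0$, and suppose that $|f(hy)-f(y)|\le\eta$ for all $h\in U$ and $y\in Y$. Put $F=f\circ\phi$. There are a neighborhood $V$ and a null set $N$ such that $|F(gx)-F(x)|\le3\eta$ whenever $g\in V$ and both $x$ and $gx$ lie in $X_U\setminus N$.
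\end{claim}

Take a local Haar sequence in $U$ and write $P_nu=\sum_h\nu_n(h)\,u\circ h$. Then $|P_nF-F|\le\eta$ a.e. Choose continuous $u_k:X\to[0,1]$ which converge to $F$ a.e. We may assume that, for each $k$, $P_n|u_k-F|$ converges a.e.\ to a function $r_k$. If $\lambda$ is $U$-bounded, then
\[
\int r_k\,d\lambda\le\int|u_k-F|\,d\lambda'\longrightarrow0 .
\]
Passing to a subsequence, we may assume that $r_k\to0$ a.e.\ on $X_U$. Off a null set we have $\limsup_n|P_nu_k-F|\le\eta+r_k$ for all $k$.

Let $V$ be as in Definition~\ref{D:haar} for $\epsilon=\eta$. By compactness, $u_k\circ w\to u_k$ uniformly as $w\to1$. Therefore
\[
\limsup_n|P_nu_k(gx)-P_nu_k(x)|\le\eta
\]
for every $g\in V$ and \emph{every} $x\in X$. So $|F(gx)-F(x)|\le3\eta+r_k(x)+r_k(gx)$ when $x$ and $gx$ avoid the null set. Letting $k\to\infty$ proves the claim.

Now let $f$ range over a countable family which separates the points of $Y$, let $\eta$ range over the positive rationals, and let $U,U'$ range over a countable neighborhood basis. Using Lemma~\ref{L:bounded}, choose a $\Gamma$-invariant conull Borel set $X_0\subseteq\bigcup_UX_U$ such that
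\begin{itemize}
\item $X_0$ avoids all the sets $N$ of the claim;
\item $\phi$ is $\Gamma$-equivariant on $X_0$;
\item \eqref{E:conj} holds exactly within $X_0$ for $\gamma\in\Gamma$.
\end{itemize}

Suppose that $x$ and $y=gx$ both lie in $X_0$, and choose $U'$ with $x,y\in X_{U'}$. Given $f$ and $\eta$, choose $U\subseteq U'$ which satisfies the hypothesis of the claim and has $\gamma^{-1}U\gamma\subseteq U'$ for all $\gamma$ near $g$. If $\gamma\in\Gamma$ is close enough to $g$, then $\gamma x$ and $y$ lie in $X_U\cap X_0$ and $g\gamma^{-1}\in V$. Hence $|f(\phi(y))-f(\gamma\phi(x))|\le3\eta$. Letting $\gamma\to g$ and $\eta\to0$, we conclude that $\phi(gx)=g\phi(x)$.

It follows that $\phi'(gx)=g\phi(x)$, for $x\in X_0$, is a well defined equivariant map on the analytic set $GX_0$. Its graph is analytic, so it extends to a Borel map $\phi'$ on $X$. The set of $x$ with $\phi'(gx)=g\phi'(x)$ for all $g$ is coanalytic and invariant, and it contains $GX_0$. By the invariant separation theorem \cite[14.14]{Kechris}, an invariant Borel set lies between the two.
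\end{proof}

\begin{proof}[Proof of {\rm(C)}]
Apply Lemma~\ref{L:smooth} with $u=1$ and $\eta=2^{-k}$, and take the supremum over $t$. We obtain functions $F_k:X\times H\to[0,1]$, which are $1$-Lipschitz in $a$, and symmetric subadditive functions $\omega_k$ on $G$, which tend to $0$ at $1$. They satisfy
\[
\sup_a|F_k(gx,\alpha(g,x)a)-F_k(x,a)|\le\omega_k(g)\qquad\text{a.e.}
\]
Moreover, for a.e.\ $x$, the functions $F_k(x,\cdot)$ converge uniformly to $z(a)=(1-d(a,1))_+$.

Let $Y$ be the set of sequences $\psi=(\psi_k)$ of functions $G\times H\to[0,1]$ with
\[
|\psi_k(g,a)-\psi_k(g',a')|\le\omega_k(g'g^{-1})+d(a,a').
\]
It is compact and metrizable in the topology of pointwise convergence. The formulas $(g\psi)_k(g',a)=\psi_k(g'g,a)$ and $(b\psi)_k(g',a)=\psi_k(g',b^{-1}a)$ define commuting continuous actions of $G$ and $H$ on $Y$.

For a.e.\ $x$ there is a unique $\Psi(x)\in Y$ with $\Psi(x)_k(g,a)=F_k(gx,\alpha(g,x)a)$ for all $g\in\Gamma$. For each fixed $g\in G$ the same formula holds a.e. The cocycle identity therefore gives, for each $g\in G$,
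\begin{equation}\label{E:Psi}
\Psi(gx)=\alpha(g,x)\,g\,\Psi(x)\qquad\text{a.e.}
\end{equation}

Let $Y_0$ be the set of $\psi\in Y$ such that $b_n\psi\to\psi$ implies $b_n\to1$ in $H$. This set is invariant under $G$ and $H$. It is Borel, because the condition can be checked on a countable dense subset of $H$. It contains $\Psi(x)$ for a.e.\ $x$. Indeed, if $b_n\Psi(x)\to\Psi(x)$, then $F_k(x,b_n^{-1})\to F_k(x,1)$ for every $k$, and so $z(b_n^{-1})\to1$.

For $\psi\in Y_0$, the map $b\mapsto b\psi$ is a homeomorphism of $H$ onto the orbit of $\psi$. So $H$ acts freely on $Y_0$ and its orbits there are $G_\delta$ sets. By the Baire category theorem, distinct orbits in $Y_0$ have distinct closures, and hence the orbit equivalence relation on $Y_0$ is smooth. A smooth orbit equivalence relation of a Borel action of a Polish group has a Borel transversal \cite{Burgess}. Let $T\subseteq Y_0$ be one.

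For $g\in G$ and $\tau\in T$, define $g*\tau\in T$ and $\sigma(g,\tau)\in H$ by $\sigma(g,\tau)\,g\tau=g*\tau$. Then $*$ is a Borel action of $G$ on $T$, and $\sigma$ is a strict Borel cocycle over it. Choose Borel maps $b:X\to H$ and $\phi:X\to T$ with $b(x)\Psi(x)=\phi(x)$ a.e. By \eqref{E:Psi}, for each $g$ and a.e.\ $x$,
\[
\phi(gx)=g*\phi(x),\qquad \alpha(g,x)=b(gx)^{-1}\,\sigma(g,\phi(x))\,b(x).
\]
By (U), we may assume that $\phi$ is equivariant on an invariant conull Borel set. Define $\alpha'$ on that set by the right side of the second formula, and put $\alpha'=1$ elsewhere. Then $\alpha'$ is strict.
\end{proof}

This completes the proof of Theorem~\ref{T:haar}. Theorem~\ref{T:current} follows from it and Lemma~\ref{L:current}.

\section{Proof of the main theorem}

Let $G$ be an abelian Polish group. For a continuous character $\chi:G\to\Tbb$, let $\tilde\chi(g)$ be the representative of $\chi(g)$ in $(-1/2,1/2]$. For a neighborhood $U$, let $U^\circ$ be the set of continuous characters with $|\tilde\chi|\le1/4$ on $U$, and put
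\[
|g|_U=4\sup_{\chi\in U^\circ}|\tilde\chi(g)| .
\]
This function is symmetric and subadditive. The set $U$ is \emph{quasi-convex} if $U=\{g:|g|_U\le1\}$, and $G$ is \emph{locally quasi-convex} if such sets form a neighborhood basis.

Let $L_U$ be the linear span of the functions $\tilde\chi|_U$ for $\chi\in U^\circ$. Each $v\in L_U$ is continuous and \emph{locally additive}:
\[
v(g+h)=v(g)+v(h)\qquad\text{whenever }g,h,g+h\in U.
\]
For $v=\tilde\chi$ this holds because the two sides differ by an integer of absolute value at most $3/4$. In particular, if $g,2g,\dots,Ng\in U$, then $|g|_U\le1/N$. So $|\cdot|_U$ is continuous.

\begin{lem}\label{L:random}
If $G$ is locally quasi-convex and not nuclear, then it has a quasi-convex neighborhood $U$ with the following property. For every neighborhood $V\subseteq U$ and every $\delta>0$, there are a finite probability space $\Omega$ and elements $v_i\in L_U$ and $g_i\in V$, for $i\in\Omega$, such that
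\[
v_i(g_i)=1\quad(i\in\Omega),\qquad \Ebb_i|v_i(g)|\le\delta\quad(g\in U).
\]
\end{lem}

\begin{proof}
Say that $V\subseteq U$ is \emph{dominated} by $U$ if there is a constant $C$ such that, for all finite families $v_i\in L_U$,
\[
\sum_i\sup_{g\in V}v_i(g)^2\le C\sup_{g\in U}\sum_iv_i(g)^2 .
\]
Suppose that $V$ is not dominated by $U$. Then there are $v_i\in L_U$ and $g_i\in V$ with $v_i(g_i)\neq0$ and
\[
\sup_{g\in U}\sum_iv_i(g)^2\le\delta^2\sum_iv_i(g_i)^2 .
\]
Give $i$ a probability proportional to $v_i(g_i)^2$, and replace $v_i$ by $v_i/v_i(g_i)$. This produces the required data. It therefore suffices to show that $G$ is nuclear if every quasi-convex neighborhood dominates some neighborhood.

Fix a quasi-convex neighborhood $U=U_0$ and fix $m$. Choose quasi-convex neighborhoods $U_0\supseteq U_1\supseteq\dots\supseteq U_{2m+1}=V$, each dominating the next. Let $F_j$ be the closure of $L_{U_j}$ in $\ell^\infty(U_j)$. Since $U_j^\circ\subseteq U_{j+1}^\circ$, restriction maps $F_j$ into $F_{j+1}$, and domination implies that this operator is $2$-summing.

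We use two standard facts \cite[Chapters 2 and 4]{DJT}. First, by Pietsch's theorem the restriction operator can be written as $B_jA_j$, where $A_j$ is a $2$-summing operator into a Hilbert space and $B_j$ is bounded. Second, a $2$-summing operator between Hilbert spaces is Hilbert--Schmidt. Thus
\[
T=(A_{2m}B_{2m-1})\cdots(A_1B_0)
\]
is a product of $2m$ Hilbert--Schmidt operators, and its singular values are $O(k^{-m})$. The restriction from $U$ to $V$ equals $B_{2m}TA_0$. After multiplying $T$ by a constant, we obtain vectors $a_\chi,b_g$ with $\|a_\chi\|\le1/4$, $\|b_g\|\le1$, and
\begin{equation}\label{E:factor}
\tilde\chi(g)=\langle Ta_\chi,b_g\rangle\qquad(\chi\in U^\circ,\ g\in V).
\end{equation}
By local additivity, \eqref{E:factor} persists if we replace $V$ by $\{g:g,\dots,Ng\in V\}$, $b_g$ by $b_{Ng}$, and $T$ by $T/N$. So, given $c>0$, we may assume that the $k$th singular value of $T$ is at most $ck^{-m}$.

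Let $E$ be the real vector space with basis $V$, let $K$ be the subgroup generated by the basis, and let $\phi:K\to G$ be the summation map. Put
\[
p(x)=\Big\|\sum x_gb_g\Big\|,\qquad q(x)=\Big\|T^*\sum x_gb_g\Big\| .
\]
Then $d_k(p,q)\le ck^{-m}$ and $V\subseteq\phi(K\cap\{p\le1\})$. If $x\in K$ and $q(x)\le1$, then \eqref{E:factor} gives $|\sum x_g\tilde\chi(g)|\le1/4$ for all $\chi\in U^\circ$. Since $U$ is quasi-convex, $\phi(x)\in U$. Hence $G$ is nuclear.
\end{proof}

For the next three lemmas, assume that $G$ is locally quasi-convex and not nuclear, and fix $U$ as in Lemma~\ref{L:random}.

Let $\tilde G$ be the subgroup of $G\times\Rbb^{U^\circ}$ generated by the points $(g,(\tilde\chi(g))_\chi)$ for $g\in U$. Identify $U$ with the set of these points, and take the neighborhoods of $G$ contained in $U$ as a neighborhood basis in $\tilde G$. By local additivity this defines a group topology, for which $\tilde G$ is locally isomorphic to $G$. The group $\tilde G$ is metrizable, complete, and generated by the separable set $U$, so it is Polish. Every $v\in L_U$ extends to a continuous homomorphism $\tilde G\to\Rbb$.

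Fix a compatible invariant metric on $\tilde G$. Apply Lemma~\ref{L:random} recursively to obtain $\Omega_n$, $v_{n,i}$, $g_{n,i}$, and $\delta_n\le2^{-n}$, for $n\ge0$, such that:
\begin{enumerate}
\item[(i)] $v_{n,i}(g_{n,i})=1$, and $\Ebb_i|v_{n,i}(g)|\le\delta_n$ for $g\in U$;
\item[(ii)] $g_{n,i}$ is within $2^{-n}$ of $0$, and $|v_{m,j}(g_{n,i})|\le2^{-n}$ for all $m<n$ and $j\in\Omega_m$;
\item[(iii)] $|\Omega_m|\,\delta_n\le2^{-n}$ for all $m<n$.
\end{enumerate}
Let $\Omega=\prod_n\Omega_n$ with the product measure $\Pr$. We write $v_n=v_{n,\omega_n}$ and $g_n=g_{n,\omega_n}$, regarded as random variables on $\Omega$. Since $U$ generates $\tilde G$,
\begin{equation}\label{E:sum}
\sum_n\Ebb|v_n(g)|<\infty\qquad(g\in\tilde G).
\end{equation}

\begin{lem}\label{L:notC}
$G$ does not satisfy {\rm(C)}, even for the trivial action on $\Omega$.
\end{lem}

\begin{proof}
For $\omega\in\Omega$ and $g\in U$ put
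\[
\ell_\omega(g)=\min\Big(1,\ |g|_U+\sum_n|v_n(g)|\Big),
\]
and put $\ell_\omega(g)=1$ for $g\in G\setminus U$. If $\ell_\omega(g)+\ell_\omega(h)<1$, then $g$, $h$, and $g+h$ all lie in $U$. So local additivity shows that $\ell_\omega$ is subadditive, and it is clearly symmetric. By (i) and dominated convergence, $\Ebb\,\ell_\omega(g)\to0$ as $g\to0$. On the other hand, for every $\omega$ we have $g_n\to0$ and $\ell_\omega(g_n)=1$.

Let $\Gamma$ be a countable dense subgroup of $G$ containing all the $g_{n,i}$. Let $H$ be a Polish group into which every Polish group embeds \cite{Usp}. For each $\omega$, embed the Hausdorff completion of $(\Gamma,\ell_\omega)$ in $H$. This gives a homomorphism $\rho_\omega:\Gamma\to H$ such that $\rho_\omega(\gamma_k)\to1$ if and only if $\ell_\omega(\gamma_k)\to0$. That condition on the pair $(\omega,\rho_\omega)\in\Omega\times H^\Gamma$ is Borel. By the Jankov--von Neumann theorem, we may take $\omega\mapsto\rho_\omega$ to be measurable.

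If $\gamma_k\to0$ in $\Gamma$, then along a subsequence $\ell_\omega(\gamma_k)\to0$ a.e., and so $\rho_\omega(\gamma_k)\to1$ a.e. Thus $\rho$ defines a continuous homomorphism from $\Gamma$ into $L^0(\Pr,H)$, which extends continuously to $G$. A jointly Borel version of the extension is an almost cocycle $\alpha$ for the trivial action.

Suppose that $\alpha'$ is a strict cocycle as in (C). Each $\alpha'(\cdot,\omega)$ is a Borel homomorphism $G\to H$ and is therefore continuous. For a.e.\ $\omega$ it agrees with $\rho_\omega$ on $\Gamma$. For such $\omega$ we get $\ell_\omega(g_n)\to0$, a contradiction.
\end{proof}

\begin{lem}\label{L:notU}
$\tilde G$ does not satisfy {\rm(U)}.
\end{lem}

\begin{proof}
Let $\tilde G$ act on $\Omega\times\Rbb^\Nbb$ by $g(\omega,t)=(\omega,(t_n+v_n(g))_n)$. For $e=0,1$ let $\gamma_e$ be the product of Gaussian measures with mean $e$ and variance $1$, and let $\mu_e=\Pr\times\gamma_e$. By \eqref{E:sum} and the Cameron--Martin theorem, both $\mu_0$ and $\mu_1$ are quasi-invariant.

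The set $A$ on which the averages of the $t_n$ tend to $0$ has $\mu_0(A)=1$ and $\mu_1(A)=0$. So its indicator is a.e.\ invariant under each $g$ with respect to $\mu=(\mu_0+\mu_1)/2$. If (U) held, there would be an invariant Borel set $A'$ with $\mu_0(A')=1$ and $\mu_1(A')=0$.

By (ii), the series $g_\omega=\sum_mg_m$ converges in $\tilde G$ for every $\omega$. Since $v_n$ is independent of $g_m$ for $m<n$, (i) and (ii) give
\[
\Ebb\,|v_n(g_\omega)-1|\le n\delta_n+2^{-n}.
\]
Hence, for a.e.\ $\omega$, the sequence $(v_n(g_\omega)-1)_n$ lies in $\ell^2$. For such $\omega$, the element $g_\omega$ carries the measure $\gamma_0$ on the fiber over $\omega$ to a measure equivalent to $\gamma_1$. But for a.e.\ $\omega$ the section of $A'$ is $\gamma_0$-conull, $\gamma_1$-null, and invariant under $g_\omega$. This is a contradiction.
\end{proof}

\begin{lem}\label{L:whirly}
$\tilde G$ has a whirly action on an atomless probability space.
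\end{lem}

\begin{proof}
We define continuous measure preserving actions on spaces $(X_n,\mu_n)$. Let $X_0=[0,1]$ with the trivial action. Let $X_{n+1}=X_n\times X_n\times\Omega_n\times\Tbb$, with the product measure and the action
\[
g(y,y',i,t)=\big(gy,\ gy',\ i,\ t+\tfrac12v_{n,i}(g)\big).
\]
Define $p_n:X_{n+1}\to X_n$ by $p_n(y,y',i,t)=y$ if $t\in[0,1/2)$, and $p_n(y,y',i,t)=y'$ otherwise. This map preserves measure, and it commutes with $g$ outside a set of measure at most $\Ebb|v_n(g)|$.

Let $(X,\mu)$ be the inverse limit of the spaces $X_n$ under the maps $p_n$. It is atomless, because $X_0$ is. Fix $g\in\tilde G$. By \eqref{E:sum} and the Borel--Cantelli lemma, for a.e.\ $x=(x_n)$ there is a unique point $T_gx\in X$ with $(T_gx)_n=gx_n$ for all large $n$. Moreover,
\begin{equation}\label{E:approx}
\mu\{x:(T_gx)_n\ne gx_n\}\le\sum_{m\ge n}\Ebb|v_m(g)| .
\end{equation}
It follows that $T_g$ preserves $\mu$ and that $T_gT_h=T_{g+h}$ a.e. The right side of \eqref{E:approx} tends to $0$ uniformly for $g\in U$, and each action on $X_n$ is continuous. So $g\mapsto T_g$ is a Boolean action.

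To see that it is whirly, let $A,B\subseteq X$ have positive measure and let $\eta>0$. For all large $n$ there are $A_n,B_n\subseteq X_n$ whose preimages in $X$ are within $\eta$ of $A$ and $B$. Let $i(x)$ be the $\Omega_n$-coordinate of $x_{n+1}$, and define
\[
\Theta x=T_{g_{n,i(x)}}x,\qquad D=\{x:(\Theta x)_{n+1}=g_{n,i(x)}x_{n+1}\}.
\]
By \eqref{E:approx} and (iii), $\mu(X\setminus D)\le|\Omega_n|\sum_{m>n}\delta_m\le2^{-n}$. On $D$ we have $i(\Theta x)=i(x)$. Consequently $\mu(D\cap\Theta^{-1}C)\le\mu(C)$ for every Borel set $C$.

By (i), the element $g_{n,i}$ rotates the coordinate $t$ over $i$ by exactly $1/2$. So one of the points $p_n(x_{n+1})$ and $p_n(g_{n,i(x)}x_{n+1})$ is determined by $y$ and the other by $y'$. Conditioning on $i$ and $t$ shows that their joint law is $\mu_n\times\mu_n$. Therefore
\[
\mu(A\cap\Theta^{-1}B)\ge\mu_n(A_n)\,\mu_n(B_n)-2^{-n}-2\eta .
\]
This is positive when $\eta$ is small and $n$ is large. Then $\mu(T_{g_{n,i}}A\cap B)>0$ for some $i\in\Omega_n$, and $g_{n,i}$ is within $2^{-n}$ of $0$.
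\end{proof}

We are now ready to assemble the main result.

\begin{proof}[Proof of Theorem~\ref{T:main}]
If $G$ is nuclear, then by Lemma~\ref{L:nuclear} every Polish group locally isomorphic to $G$ has local Haar sequences. Theorem~\ref{T:haar} then gives (2), (3), and (4). Condition (3) implies (5), since a whirly action on an atomless space has no spatial model \cite{GTW}. If $G$ is not nuclear, then Lemmas~\ref{L:notC}, \ref{L:notU}, and \ref{L:whirly} show that (2), (4), and (5) fail.
\end{proof}

\section{Concluding remarks}

Suppose that $G$ is a separable Fr\'echet space. The conclusion of Lemma~\ref{L:random} passes to smaller quasi-convex neighborhoods, so we may take $U$ to be closed, symmetric, and convex. The elements of $L_U$ are then restrictions of continuous linear functionals, and $\tilde G=G$. A locally convex space is a nuclear group exactly when it is a nuclear space \cite[\S8]{Ban}. So each of (P), (U), (C), and the absence of whirly actions is by itself equivalent to nuclearity of the space $G$.

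The equivalence of (1) and (2) also holds for every closed abelian subgroup $G$ of the unitary group of a separable Hilbert space, and hence for every closed abelian group of measure preserving transformations. Indeed, for such groups (C) implies local quasi-convexity. By the spectral theorem, $G$ embeds in some $L^0(\sigma,\Tbb)$, and (C) shows that the embedding is given by a random continuous character $\chi$. For each $N$ there is a neighborhood $V$ such that $\chi,2\chi,\dots,N\chi\in V^\circ$ with probability at least $1-1/N$. On that event $|\tilde\chi|\le1/4N$ on the quasi-convex neighborhood $\{g:|g|_V\le1\}$. These neighborhoods therefore form a basis.

Some hypothesis on $G$ is needed in Theorem~\ref{T:main}. Abelian groups with no nontrivial unitary representations \cite{HC} have only trivial Boolean actions, so Boolean actions cannot detect their structure. We do not know whether (C) implies nuclearity for every abelian Polish group.

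We will finish by noting two things which our results do not settle. First, we have characterized the local form of (P), but not (P) for a single given group. The groups $C(M,\Tbb)$ with $M$ countable show that point realization is not a local property, at least for measure preserving actions. Second, the converse direction uses commutativity in an essential way. We do not know which nonabelian Polish groups satisfy (C), or whether a closed group of measure preserving transformations which satisfies (P), (U), and (C) must have a structure resembling a local Haar sequence.

\end{document}
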